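# Exact Minimum-Cost Flow in External Memory with Sublinear I/O

Claude

*Autonomous unpublished manuscript*

Maximum flow and minimum-cost flow can be computed in almost-linear time, but the algorithms that achieve this make long chains of dependent random accesses. When the graph is on disk, their analyses give no better bound than one I/O per operation. Interior point methods can use whole disk blocks, but they process the entire graph polynomially many times.

In this paper we compute an exact minimum-cost flow in a directed graph with $E$ arcs and polynomially bounded integer data using $E^{1+o(1)}/\sqrt B$ I/Os, where $B$ is the block size. On sparse graphs this matches, up to the $E^{o(1)}$ factor, the Mehlhorn–Meyer bound for undirected breadth-first search. The same bound follows for maximum flow, minimum $s$–$t$ cut, weighted bipartite matching and exact densest subgraph. The algorithm also gives a parallel tradeoff of $E^{1+o(1)}K$ work and $E^{1+o(1)}/K$ depth for every $1\le K\le\sqrt E$.

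## 1 Introduction

Bender, Farach-Colton, Jacob, Komlós, Tench and West [4] argue that graph sketches are too large for RAM, and ask whether computations built on random access can be redesigned to use disk efficiently. For maintaining a vertex-based sketch they give a general answer. They leave open the cost of *extraction*, which includes solving the problem on the sparse graph that the sketch produces.

Their most expensive extraction procedures are those for problems related to flow. They use an approximate maximum flow algorithm for cuts, and a 2-approximation for densest subgraph, which flow solves exactly. This reflects a gap in the external-memory literature. There are I/O-efficient algorithms for connectivity [10], breadth-first search [24] and topological sorting [7], but we know of nothing comparable for exact flow or bipartite matching.

**Question 1.** *Can exact flow problems on sparse graphs be solved with polynomially fewer I/Os than edges, whenever blocks have polynomial size?*

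**The technical challenge.** Two approaches suggest themselves. The algorithm of Chen et al. [9] performs $E^{1+o(1)}$ updates, each depending on the previous one, so it costs $E^{1+o(1)}$ I/Os. A classical interior point method performs $\widetilde O(\sqrt V)$ iterations that each reduce to sorting [22, 25], so it costs $\widetilde O(E\sqrt V/B)$ I/Os. When $B\le\sqrt V$, neither bound is below $E$.

### 1.1 Overview of Results

We answer Question 1 affirmatively. Throughout, graphs have no isolated vertices and $B\le E$.

**Theorem 1.1.** *Given a directed graph with $E$ arcs and integer capacities, costs and demands of magnitude $E^{O(1)}$, a randomized algorithm finds an integral minimum-cost flow, or reports infeasibility, using $E^{1+o(1)}/\sqrt B$ I/Os. It succeeds with high probability (w.h.p.).*

The proof combines three ideas. Let $k=E/B$, the number of random accesses that cost as much as one scan.

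**Medium steps.** We follow the central path of the logarithmic barrier in $\widetilde O(\sqrt B)$ steps. Each step leaves an error of about $k$ in the barrier objective. The total error to be corrected is therefore only about $E/\sqrt B$.

**A summary of small changes.** Most of a correction consists of tiny changes to very many arcs, and we cannot pay an I/O for each. We model these changes by an undirected network with lengths and capacities. Using only sorting-like operations, we summarize this network by a few shallow forests.

**Fetching arcs on demand.** A few arcs may need large changes, and we do not know which. We run a dynamic min-ratio cycle solver on a small graph of arcs and forest edges. When a forest edge fills up, we fetch the arcs it represents. The progress made in filling it pays for the fetch.

## 2 Preliminaries

**Flows.** Every edge has a reference orientation, and a *flow* is a real vector on the edges. Its *divergence* is the vector of net outflows. A *circulation* has divergence zero. A *unit flow from $\nu$ to $\nu'$*, for distributions on vertices, has divergence $\nu-\nu'$. We treat walks as unit flows.

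A *network* is an undirected multigraph with lengths $\ell_e>0$ and capacities $u_e>0$. In a network, a flow $f$ has *cost* $\sum_e\ell_e|f_e|$ and *congestion* $\max_e|f_e|/u_e$.

**External-memory model.** One I/O moves $B$ consecutive words between disk and RAM [1]. RAM need only hold a sufficiently large constant number of blocks.

We use a size parameter $m=\Theta(E)$. A *sweep* is a randomized PRAM computation with $m^{1+o(1)}$ work and $m^{o(1)}$ depth. A PRAM step can be simulated by sorting [10], so a sweep costs $m^{1+o(1)}/B$ I/Os. A step of an ordinary sequential algorithm costs $O(1)$ I/Os. A positive number is *polynomially bounded* if it lies between $m^{-O(1)}$ and $m^{O(1)}$.

**The barrier error.** For $z>-1$ let $\omega(z)=z-\ln(1+z)$. We use three elementary inequalities:

$$
\omega(z)\ge\tfrac14\min(z^2,|z|),\qquad
\omega(z)\le z^2\ \ (|z|\le\tfrac12),\qquad
\delta|z|\le\omega(z)+\delta^2\ \ (0\le\delta\le\tfrac14). \tag{1}
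$$

**Min-ratio cycles.** We use the following data structure as a black box.

**Theorem 2.1 (Min-ratio cycle solver, restated from [8]).** *There are $\kappa_0=N^{-o(1)}$ and a deterministic data structure with parameters $q,\xi\in(0,1)$ that maintains a circulation $F$, initially zero, on a graph with at most $N$ vertices under edge insertions. Each edge has a length $\bar L_a>0$ and a gradient $\bar g_a$. A step does one of two things:*

- *It adds to $F$ a circulation $Z$ with $\bar g\cdot Z\le-q\xi$ and $\|\bar LZ\|_1\le\xi$.*
- *It gets stuck, certifying that $\bar g\cdot Z\ge-(q/\kappa_0)\|\bar LZ\|_1$ for all circulations $Z$.*

*After a step it reports some edges with their flows, and the caller may reset their lengths and gradients. The last reported flow $\bar F_a$, initially zero, then satisfies $\bar L_a|F_a-\bar F_a|\le\xi$ on every edge. If all numbers have $\operatorname{polylog}N$ bits, then $N$ insertions, $N$ steps and the output of $F$ take $N^{1+o(1)}\operatorname{poly}(1/(q\xi))$ time.*

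## 3 Detailed Discussion of Results

We prove a tradeoff between sweeps and sequential computation.

**Theorem 3.1.** *For every integer $1\le k\le m$, the problem of Theorem 1.1 can be solved w.h.p. in $m^{o(1)}\sqrt{m/k}$ rounds. Each round consists of $O(1)$ sweeps and $km^{o(1)}$ sequential steps.*

Taking $k=\lceil m/B\rceil$ gives Theorem 1.1.

| Approach | I/O cost | When $E=O(V)$ and $B=\sqrt V$ |
|---|---|---|
| Almost-linear-time algorithm [9] | $E^{1+o(1)}$ | $V^{1+o(1)}$ |
| Simulated interior point method [22, 25] | $\widetilde O(E\sqrt V/B)$ | $\widetilde O(V)$ |
| Theorem 1.1 | $E^{1+o(1)}/\sqrt B$ | $V^{3/4+o(1)}$ |

**Comparison to existing external-memory bounds.** The improvement over both earlier rows is polynomial whenever $V^{\Omega(1)}\le B\le V^{1-\Omega(1)}$. The result is asymptotic. It gives no improvement for polylogarithmic $B$, and it does not reach the sorting bound.

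**Comparison to existing parallel algorithms.** Taking $k=\lceil m/K^2\rceil$ gives $E^{1+o(1)}K$ work and $E^{1+o(1)}/K$ depth. For almost-linear work, the best known depth is almost linear [19]. Depth $\widetilde O(\sqrt V)$ is known with $\widetilde O(E+V^{3/2})$ work [6]. On sparse graphs our tradeoff interpolates between these two results.

## 4 An External-Memory Algorithm for Minimum-Cost Flow

### 4.1 Following the Central Path

We first normalize the instance. Discard arcs of capacity zero and fill every other arc to half its capacity. Correct the imbalance at each vertex by a half-filled arc to or from one new vertex. Give these arcs a cost so large that an integral optimum uses them only if the original instance is infeasible.

Next replace each arc $(v,w)$, with flow $f$ and capacity $u$, by a new vertex that demands $u$. This vertex receives $f$ from $v$ at the original cost and $u-f$ from $w$ at no cost. The supply of $w$ increases by $u$.

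The problem is now to minimize $c\cdot x$ over $x\ge0$ with a prescribed integral divergence, on an **acyclic** graph with $m=\Theta(E)$ arcs. The half-filled solution $x^0$ minimizes $-\sum_e\ln x_e$. Define

$$\Phi_\mu(x)=c\cdot x/\mu-\sum_e\ln x_e .$$

Let $x^\mu$ be its feasible minimizer, and let $\operatorname{gap}_\mu(x)=\Phi_\mu(x)-\Phi_\mu(x^\mu)$. The next estimate is of a standard kind; compare [5, Chapter 11].

**Lemma 4.1.** *If $x>0$ is feasible and $0\le\delta\le1/4$, then*

$$\operatorname{gap}_{\mu/(1+\delta)}(x)\le2\operatorname{gap}_\mu(x)+2m\delta^2,\qquad c\cdot x-\mathrm{OPT}\le\mu\,(4\operatorname{gap}_\mu(x)+2m).$$

*Proof.* For feasible $y$ put $\zeta_e=y_e/x^\mu_e-1$. The gradient of $\Phi_\mu$ at $x^\mu$ is orthogonal to all circulations. Hence $c\cdot(y-x^\mu)/\mu=\sum_e\zeta_e$ and $\operatorname{gap}_\mu(y)=\sum_e\omega(\zeta_e)$.

Up to an additive constant, $\Phi_{\mu/(1+\delta)}(y)$ therefore equals $\sum_e(\omega(\zeta_e)+\delta\zeta_e)$. By (1), this lies between $-m\delta^2$ and $2\operatorname{gap}_\mu(y)+m\delta^2$, which gives the first claim. For the second, $\sum_e\zeta_e\ge-m$ at an optimum, and $\sum_e\zeta_e\le4\operatorname{gap}_\mu(x)+m$ at $x$. ∎

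The main task is to reduce the gap.

**Lemma 4.2.** *There is $\gamma=m^{o(1)}$ with the following property. Let $x$ be feasible, and let $\mu$ and all $x_e$ be polynomially bounded. One round finds a feasible $x'>0$ with $\Phi_\mu(x')\le\Phi_\mu(x)$. If $\operatorname{gap}_\mu(x)\ge\gamma^3k$, then w.h.p. the decrease is at least $km^{-o(1)}$.*

We prove this in Sections 4.2–4.4. Fix $x$ and $\mu$, and let $g=\nabla\Phi_\mu(x)$.

### 4.2 Summarizing Small Changes

Let $\hat x_e$ be the power of two in $[x_e,2x_e)$. Form a network $G$ containing, for each arc $e$ and each $r\in\{1,\frac12,\dots,2^{-\lceil\log m\rceil}\}$, a *copy* of $e$ with capacity $r\hat x_e$, length $r/\hat x_e$ and gradient $g_e$. The copy with $r=1$ is the *top copy*.

Linear cost in $G$ models quadratic cost on the arcs. Suppose a flow in $G$ has congestion $\lambda$ and cost $C$, and let $b_e$ be its total on the copies of $e$, divided by $x_e$. Then

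$$\|b\|_\infty\le4\lambda,\qquad\|b\|_2^2=O(\lambda C\log m). \tag{2}$$

The second bound follows from Cauchy–Schwarz, since a copy carrying $f$ satisfies $(f/\hat x_e)^2\le\lambda r|f|/\hat x_e$.

Section 5 proves the following summary lemma.

**Lemma 4.3 (Shortcuts).** *Let $G$ be a network of size $m^{1+o(1)}$ whose lengths and capacities are polynomially bounded powers of two, and let $\|g\|_\infty\le m^{O(1)}$. For some $2^{\sqrt{\log m}}\le\gamma\le m^{o(1)}$, a sweep constructs w.h.p. a collection of rooted forests and a collection of objects called test cycles. Each forest has $V(G)$ among its leaves. The root paths of a vertex, over all forests, have at most $\gamma$ edges in total.*

*Call forest edges and test cycles shortcuts. Each shortcut $a$ has a polynomially bounded capacity $u_a$ and length $h_a$, and a gradient $g_a$ of magnitude $m^{O(1)}$. They satisfy the following.*

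1. *There are integers $\chi(a,e)\ge0$ with $u_a=\sum_{e\in G}\chi(a,e)u_e$. If $\chi(a,e)>0$, then $\ell_e\le h_a$. The sweep lists all nonzero entries.*
2. *Let $F$ assign values to shortcuts, conserving flow in each forest at nodes outside $V(G)$, with $|F_a|\le\lambda u_a$. A sweep maps $F$ to a flow $f$ in $G$ whose divergence is that of the forest flows. It has $g\cdot f=\sum_ag_aF_a$, congestion at most $\gamma\lambda$ and cost at most $\gamma\sum_ah_a|F_a|$.*
3. *Fix a simple path or cycle $P$ in advance. W.h.p. there are a forest path $\hat P$ with the same ends (empty for a cycle) and a multiset $\mathcal T(P)$ of test cycles such that*
$$g\cdot P-g\cdot\hat P=\sum_{a\in\mathcal T(P)}\pm g_a,\qquad\sum_{a\in\hat P\cup\mathcal T(P)}h_a\le\gamma\,\ell(P).$$
*Each shortcut $a$ occurs in $\hat P\cup\mathcal T(P)$ at most $\sum_{e\in P}\chi(a,e)$ times.*

The *list* of a shortcut $a$ consists of the arcs whose top copy $e$ has $\chi(a,e)>0$. Each such copy has capacity $1/\ell_e\ge1/h_a$. Therefore

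$$|\operatorname{list}(a)|\le h_au_a. \tag{3}$$

We store all lists and root paths on disk.

### 4.3 One Round

Put $\kappa=1/(24\gamma)$. Call a test cycle *steep* if $|g_a|>\kappa h_a$, and let $\Gamma=\sum_{a\text{ steep}}u_a|g_a|$.

Both cases below produce a circulation $\Delta$ on the arcs with $\Delta_e/x_e=y_e^++b_e$ and $y^+\ge0$. If $\eta\le1/2$ and $\eta\|b\|_\infty\le1/4$, then convexity and (1) give

$$\Phi_\mu(x+\eta\Delta)-\Phi_\mu(x)\le\eta\Big(g\cdot\Delta+\sum_e\omega(y_e^+)\Big)+2\eta^2\|b\|_2^2. \tag{4}$$

We accept the step only if it decreases $\Phi_\mu$.

**The dense case: $\Gamma\ge k$.** Assign $-\operatorname{sign}(g_a)u_a$ to every steep cycle and apply Lemma 4.3(2). The resulting circulation has $g\cdot\Delta=-\Gamma$, congestion at most $\gamma$ and cost at most $\gamma\Gamma/\kappa$. Take $y^+=0$. By (2) and (4), a step size $\eta=m^{-o(1)}$ decreases $\Phi_\mu$ by at least $\eta\Gamma/2$. This proves Lemma 4.2 in the dense case.

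**The sparse case: $\Gamma<k$.** We maintain an *active graph*. To *activate* an arc is to insert it into this graph, together with the root paths of its ends in all forests. Initially we activate the lists of all steep cycles.

For a circulation $F$ on the active graph, let $y_a=F_a/s_a$, where $s_a=x_a$ on arcs and $s_a=u_a$ on forest edges. Write $y^+=\max(y,0)$. Define an *excess* $w$, a penalty $\psi$ and a length $L$ by the following table.

| | $w$ | $\psi$ | $L$ |
|---|---|---|---|
| arc | $(-y-1)^+$ | $e^w-1-w+\omega(y^+)$ | $e^w/(s(1+y^+))$ |
| forest edge | $(\lvert y\rvert-1)^+$ | $e^w-1-w$ | $e^w/s+h$ |

Let $\Pi(F)=g\cdot F+\sum_a\psi_a$. Run the solver of Theorem 2.1 with $N=\gamma^3k$, $q=\kappa\kappa_0/3$ and $\xi=q/16$. Give it the lengths $L$ and the gradient of $\Pi$, both evaluated at the last reported flows.

When a forest edge $a$ is first reported with $|F_a|\ge u_a/2$, we *open* it by activating its list. We stop after $k$ steps or when the solver is stuck.

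**Lemma 4.4.** *The active graph has $O(\gamma^2k)$ edges, and $\sum_a h_a|F_a|\le k$ over its forest edges. Every successful step decreases $\Pi$ by at least $q\xi/2$. All excesses are $O(\log m)$. If the solver is stuck, then every circulation $Z$ on the active graph satisfies*

$$\nabla\Pi(F)\cdot Z\ge-\kappa\|LZ\|_1. \tag{5}$$

*Proof.* By (3), at most $\Gamma/\kappa$ arcs are activated initially. Since $\bar L_a\ge h_a$, the total change of flow on forest edges, weighted by $h_a$, is at most $k$. Opening $a$ uses at least $h_au_a/2$ of this amount. By (3), openings thus activate at most $2k$ arcs. Each arc brings at most $2\gamma$ forest edges.

As functions of $F_a$, both $\psi_a'$ and $L_a$ are continuous, with derivatives at most $L_a^2$ in absolute value. During a step, $\bar L_a|F_a-\bar F_a|\le2\xi$. It follows that $L_a\in[\frac23\bar L_a,2\bar L_a]$, and that the true gradient is within $8\xi\bar L_a$ of the stored one. A successful step therefore changes $\Pi$ by at most $-q\xi+8\xi^2=-q\xi/2$. The same estimates turn the solver's certificate into (5).

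Let $w$ be the largest excess. Flows on forest edges and negative flows on arcs have magnitude at most $(1+w)m^{O(1)}$. The arcs form an acyclic graph, so every cycle of positive flow uses a forest edge or traverses an arc backwards. The same bound therefore holds on all edges. Now $\Pi(F)\le0$ gives $e^w-1-w\le(1+w)m^{O(1)}$, so $w=O(\log m)$. ∎

In particular, the solver's numbers stay in polynomial range, and it takes $km^{o(1)}$ sequential steps, including the fetches.

### 4.4 Progress When the Solver Is Stuck

The solver sees only a small part of the graph. The next lemma shows that it can get stuck only after its objective has accounted for almost the whole gap.

**Lemma 4.5.** *W.h.p., if the solver is stuck, then $\Pi(F)\le-\operatorname{gap}_\mu(x)+O(\gamma^2k)$.*

*Proof.* Let $\Delta^*=x^\mu-x$ and $z_e=\Delta^*_e/x_e>-1$. Then

$$g\cdot\Delta^*+\sum_e\omega(z_e)=-\operatorname{gap}_\mu(x). \tag{6}$$

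Assign $\Delta^*_e$ to the smallest copy of $e$ with capacity at least $|\Delta^*_e|$. If there is none, call $e$ *heavy* and use its top copy. By (1), the cost on this copy is at most $8\omega(z_e)+1/m$.

Decompose this circulation into at most $m$ weighted simple cycles that agree with it in sign. These cycles do not depend on the shortcuts. Thus w.h.p. Lemma 4.3(3) holds for all of them and all their subpaths.

*A witness in the active graph.* Cut the cycles at the arcs that are active at the end of the run. Replace each remaining segment $P$ by $\hat P$, treating an uncut cycle as one segment. Each nonempty $\hat P$ lies on root paths of ends of active arcs. We obtain a circulation $W$ on the active graph that equals $\Delta^*$ on active arcs.

Let $I=\sum_{e\text{ inactive}}\omega(z_e)$. The segments have total weighted length at most $8I+1$. Hence, over forest edges,

$$\sum_ah_a|W_a|\le\gamma(8I+1). \tag{7}$$

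By parts 1 and 3 of Lemma 4.3, the segments use a shortcut $a$ with total weight at most $u_a$, unless its list contains a heavy inactive arc. This has three consequences.

- An opened edge has $|W_a|\le u_a$. Every forest edge with positive excess has been opened, because $|F_a-\bar F_a|\le\xi u_a$.
- Every forest edge has $|W_a|/u_a\le1+h_a|W_a|$, because a nonempty list forces $h_au_a\ge1$.
- A steep cycle $a$ is used with weight at most $u_a$.

All other test cycles have $|g_a|\le\kappa h_a$. Consequently,

$$g\cdot W\le g\cdot\Delta^*+\kappa\gamma(8I+1)+k. \tag{8}$$

*Comparing $F$ with the witness.* Put $z_a=W_a/s_a$ on every active edge, and regard $\psi_a$ as a function of $y$. Let $L^\circ=e^w/(1+y^+)$ on arcs and $L^\circ=e^w$ on forest edges. Applying (5) to $W-F$ gives

$$\Pi(F)\le g\cdot W+\sum_aR_a+\kappa\sum_{a\text{ forest}}h_a|W_a-F_a|,$$

where $R=\psi(y)+\psi'(y)(z-y)+\kappa L^\circ|z-y|$.

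First consider an arc with $y>0$. Put $\zeta=(z-y)/(1+y)$. Then $R=\omega(z)-\omega(\zeta)+\kappa|\zeta|\le\omega(z)+1$ by (1).

On every other edge, $\psi'(y)(z-y)=-(e^w-1)|z-y|$ and $|z-y|\ge w$. This is immediate if $w=0$. If $w>0$, it holds because $z$ lies in the region of zero excess. There are two subcases.

- If $w\ge3$, then $R\le e^w-\frac12e^w|z-y|\le0$.
- If $w<3$, then $|y|\le4$ and $R\le e^3+\kappa|z-y|\le\kappa|z|+O(1)$.

In all cases, $R\le\omega(z)+O(1)$ on arcs and $R\le\kappa h_a|W_a|+O(1)$ on forest edges. Combining these bounds with (6)–(8) and Lemma 4.4 gives

$$\Pi(F)\le-\operatorname{gap}_\mu(x)-I+3\kappa\gamma(8I+1)+O(\gamma^2k).$$

Since $24\kappa\gamma=1$, the terms in $I$ cancel. ∎

*Proof of Lemma 4.2.* Only the sparse case remains. Suppose $\operatorname{gap}_\mu(x)\ge\gamma^3k$. Whether the solver completes $k$ steps or gets stuck, Lemmas 4.4 and 4.5 give $\Pi(F)\le-km^{-o(1)}$.

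Map the forest part of $F$ into $G$ by Lemma 4.3(2), and add the flow on the active arcs. This gives a circulation $\Delta$ with $g\cdot\Delta=g\cdot F$. In (4), let $y^+$ be the positive part of $y$ on active arcs, and let $b$ be the remainder.

By (2) and Lemma 4.4, $\|b\|_\infty\le m^{o(1)}$ and $\|b\|_2^2\le km^{o(1)}$. The parenthesis in (4) is at most $\Pi(F)$. A suitable $\eta=m^{-o(1)}$ gives the claimed decrease. ∎

### 4.5 Obtaining an Exact Solution

*Proof of Theorem 3.1.* Start at $x^0$ with $\mu=m^{O(1)}$ large enough that the gap is at most 1. Put $\delta=\frac14\sqrt{k/m}$. Repeatedly divide $\mu$ by $1+\delta$ and run $m^{o(1)}$ rounds.

By Lemma 4.1, a gap of at most $2\gamma^3k$ grows to at most $5\gamma^3k$. By Lemma 4.2, the rounds restore the former bound. After $O(\delta^{-1}\log m)$ repetitions we have $\mu\le m^{-2}$, and hence $c\cdot x<\mathrm{OPT}+1$.

To keep $x$ polynomially bounded, mix an $m^{-C}$ fraction of $x^0$ into it after each round, for a large constant $C$. By convexity this increases $\Phi_\mu$ negligibly. Then round $x$ to a much finer grid $2^{-O(\log m)}\mathbb Z$, and restore its divergence exactly along a spanning forest.

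Finally we make $x$ integral one bit at a time, following Cohen [11]. Suppose all entries are multiples of $2^{-i}$, with $i\ge1$. The arcs carrying odd multiples form a subgraph with even degrees. Split it into closed trails by pairing arcs at each vertex. Push $2^{-i}$ around each trail in a direction that does not increase the cost. This preserves feasibility and clears one bit. All bits are cleared in one sweep, and an integral solution of cost below $\mathrm{OPT}+1$ is optimal. ∎

## 5 Building the Shortcuts

We now prove Lemma 4.3. We first build one forest for one length scale. Let $t=2^{\lceil\sqrt{\log m}\rceil}$.

**Lemma 5.1.** *Let $H$ be a network of size $m^{1+o(1)}$ with polynomially bounded integer lengths and capacities. For some $\alpha=\operatorname{polylog}m$, a sweep labels every edge live or dead, and w.h.p. constructs a forest $T$ of depth $O(\log m)$, with $V(H)$ among its leaves, such that:*

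1. *Edges longer than $t$ are dead, and each edge $e$ is dead with probability at most $\ell_e/t$.*
2. *The ends of every live edge are joined in $T$. The capacity $u_a$ of $a\in T$ is the total capacity of the live edges whose forest paths use $a$.*
3. *Every node has a distribution on $V(H)$, which for $v\in V(H)$ is the point mass at $v$. Every $a\in T$ has a unit flow $\phi_a$ in $H$ between the distributions of its ends. These flows have cost at most $\alpha t$, and $\sum_au_a|\phi_a|\le\alpha u$ coordinatewise.*

The construction follows the top-down scheme of Räcke, Shah and Täubig [26], with random deletions added to keep all routes short. We begin by killing and removing the edges longer than $t$. Edges killed later no longer count in cuts, but flows may still use them.

Let $\rho=\Theta(\log^2m)$ be sufficiently large, and put $\varepsilon=1/(32\rho)$. We fix an integer $D=t\operatorname{polylog}m$ below. A *cluster* is a vertex set. A *weighting* $\sigma$ is a nonnegative vector on vertices, with total $|\sigma|$.

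### 5.1 Matching or Cutting

**Lemma 5.2.** *Let $\sigma,\tau$ be weightings of a cluster $C$ with polynomially bounded positive entries. A sweep finds a weighted family $f$ of walks in $H[C]$, of total weight $|f|$, finds a set $S\subseteq C$, and kills some edges, so that:*

1. *Each walk has length at most $D$. The load on each edge $e$, counting repeated traversals, is $O(u_e\varepsilon^{-1}\log D)$.*
2. *Each $v$ sends at most $2\sigma(v)$ and receives at most $2\tau(v)$. If $v\notin S$, it sends at least $\sigma(v)$. If $v\in S$, it receives at least $\tau(v)$.*
3. *The live edges between $S$ and $C\setminus S$ have capacity at most $\varepsilon|f|$. Each edge is killed with probability at most $2\ell_e/D$.*

*Proof.* Put $\hat u_e=8u_e/\varepsilon$. Give $e$ the current length $\lambda_e=\ell_e2^{\lfloor\mathrm{load}(e)/\hat u_e\rfloor}$. A vertex is an *unfinished source* if it has sent less than $\sigma(v)$, and an *unfinished sink* if it has received less than $\tau(v)$. A walk, possibly trivial, is *available* if it joins an unfinished source to an unfinished sink and has current length at most $D$.

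Give every initially available walk the same tiny weight $m^{-O(D)}$. Then repeatedly multiply the weights of all available walks by $1+\beta$, where $\beta$ is the largest power of two below $1/(\log D+1)$. The set of available walks only shrinks, and it is empty after $D\operatorname{polylog}m$ iterations. Available walks have equal weights, so an iteration only requires counting walks. This is a dynamic program over pairs (vertex, length so far).

An edge on an available walk has load below $\hat u_e(\log D+1)$, so an iteration adds at most $\hat u_e$ to its load. This proves part 1. The upper bounds in part 2 hold because $\beta\le1$.

Suppose $e$ ends with $\lambda_e=\ell_e2^i$ and $i\ge1$. Its load rose from $(i-1)\hat u_e$ to $i\hat u_e$ in iterations that began with current length at least $\lambda_e/4$. Every addition was made to a walk of current length at most $D$. Therefore

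$$\sum_{e:\lambda_e>\ell_e}\hat u_e\lambda_e\le4D|f|.$$

For $0\le r<D$, let $S_r$ be the vertices within final distance $r$ of an unfinished source. Each $S_r$ satisfies part 2, and $e$ crosses at most $\lambda_e$ of these $D$ cuts. The lengthened edges thus contribute average capacity at most $\varepsilon|f|/2$.

Choose $r$ u.a.r. among the at least $D/2$ values for which they contribute at most $\varepsilon|f|$. Kill the crossing edges that have $\lambda_e=\ell_e$. ∎

A *routing of $\sigma$ to a distribution $\nu$* assigns a unit flow $\phi_v$ from $v$ to $\nu$ to every $v$ in the support of $\sigma$. Its *length* is the largest cost of any $\phi_v$, and its *load* is $\sum_v\sigma(v)|\phi_v|$. Routings to the same $\nu$ can be added, by mixing proportionally at each vertex.

A routing is *cheap in $C$* if it stays in $H[C]$, has length $D\operatorname{polylog}m$, and has load at most $u\operatorname{polylog}m$. The next lemma extends a cheap routing by trimming, in the spirit of [26, 27].

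**Lemma 5.3.** *Let $\sigma,\tau$ be polynomial-size integer weightings of $C$, and suppose $\tau$ has a cheap routing to $\nu$. With $O(\log m)$ uses of Lemma 5.2 we can find a partition $C=U\sqcup S$ and a number $\varphi\le2|\sigma|$ as follows. Let $Y(v)$ be the capacity of the live $U$–$S$ edges at $v$. Then:*

1. *$\sigma(U)\le\varphi$, $\ \tau(S)\le2\varepsilon\varphi$, and $|Y|\le4\varepsilon\varphi$.*
2. *$\sigma|_U+Y$ has a cheap routing to $\nu$.*
3. *Some $\sigma'\le2\sigma$ with $|\sigma'|=\varphi$ has a cheap routing to $\nu$.*

*Proof.* Start with $U=C$ and $\sigma_0=\sigma$. In iteration $i$, apply Lemma 5.2 in $U$ with sources $\sigma_i$ and sinks $\tau/\varepsilon$. It returns $f_i$ and $S_i$. Remove $S_i$ from $U$, and let $\sigma_{i+1}(v)$ be the live capacity between $v\in U$ and $S_i$.

Then $|f_{i+1}|\le2|\sigma_{i+1}|\le2\varepsilon|f_i|$. By integrality, $\sigma_i$ vanishes after $O(\log m)$ iterations. With $\varphi=|f_0|$ we have $\sum_i|f_i|\le2\varphi$, and part 1 follows.

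Every $v$ in the final $U$ has sent at least $\sigma(v)+Y(v)$, and the sinks have received $O(\varepsilon^{-1}\log m)\tau$. Follow these walks and then the routing of $\tau$. Weight $Y(v)$ at $v\in S$ first crosses its own cut edges into $U$. This proves part 2. For part 3, let $\sigma'$ be the amounts sent by $f_0$. ∎

### 5.2 A Forest for One Scale

The *inner weighting* of a partition of $C$ gives each vertex its live capacity to the other parts.

**Lemma 5.4.** *For $|C|\ge2$, a sweep finds w.h.p. a partition of $C$ into parts of size at most $|C|/2$ whose inner weighting has a cheap routing to some distribution. It uses Lemma 5.2 $O(\rho^2\log m)$ times.*

*Proof.* Start with singletons. We make a sequence of attempts. Let $A$ be the inner weighting at the start of an attempt. If $A=0$, we are done.

Suppose we find a cut of live capacity at most $4\varepsilon|A|$ whose side with fewer vertices has weight at least $|A|/(2\rho)$. Then we *restart*: make that side a single part, and intersect the old parts with the other side. The new total weight is at most

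$$|A|\big(1-1/(2\rho)+8\varepsilon\big)=|A|\big(1-1/(4\rho)\big).$$

There are therefore $O(\rho\log m)$ attempts.

*Finding a core.* We seek a set $R$ with $A(R)\ge|A|/64$ such that $A|_R$ has a cheap routing. A single vertex of that weight suffices. If there is none, we play a cut-matching game [21, 26].

Initially $R$ is the support of $A$. Each $v\in R$ has a distribution $p_v$, initially the point mass at $v$. Repeat the following $\rho$ times.

- Project the $p_v$ onto a random sign vector, obtaining numbers $\pi_v$. Let $\theta$ be their $A$-weighted median. After possibly changing signs, the vertices above $\theta$ contribute at least half of $\sum_RA(v)(\pi_v-\theta)^2$.
- Form $X$ by taking vertices above $\theta$ in decreasing order, until their weight reaches $A(R)/32$ or none remain. Let $X'=\{v\in R:\pi_v\le\theta\}$.
- Apply Lemma 5.2 with sources $A|_X$ and sinks $A|_{X'}/2$. If $A(X\cap S)\ge|A|/(2\rho)$, restart.
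- Otherwise remove $X\cap S$ from $R$ and discard its walks. Scale the other walks down so that each remaining source $v$ sends exactly $A(v)$. Let $Q_{vw}=Q_{wv}$ be the weight of walks between $v$ and $w$. Simultaneously set
$$p_v\leftarrow p_v+\sum_w\frac{Q_{vw}}{2A(v)}(p_w-p_v).$$

Throughout, $A(R)\ge|A|/2$, and hence $A(X)\le A(R)/16$. Thus $|f|\le A(R)/8$ and $A(X'\cap S)\le A(R)/4$. At a restart, both sides of the cut therefore have the required weight.

Consider the potential

$$\Psi=\sum_{\{v,w\}\subseteq R}A(v)A(w)\|p_v-p_w\|_2^2=A(R)\sum_{v\in R}A(v)\|p_v-\bar p\|_2^2,$$

where $\bar p$ is the weighted mean. Removing $v$ decreases $\Psi$ by at least $A(v)\sum_{w\in X'}A(w)\|p_v-p_w\|^2$.

The averaging step decreases $\Psi$ by at least $\frac{|A|}4\sum_{\{v,w\}}Q_{vw}\|p_v-p_w\|^2$. Indeed, $Q$ has row sums at most $A$. Its $A$-normalized Laplacian $\mathcal N$ thus has spectrum in $[0,2]$, so $(\mathrm{Id}-\mathcal N/2)^2\preceq\mathrm{Id}-\mathcal N/2$.

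W.h.p., $(\pi_v-\pi_w)^2=O(\log m)\|p_v-p_w\|^2$ for all pairs. The total decrease is then

$$\Omega\Big(\frac{|A|}{\log m}\Big)\sum_{v\in X}A(v)(\pi_v-\theta)^2 .$$

By the choice of $X$, this sum is at least $\frac1{32}\sum_RA(v)(\pi_v-\theta)^2$. The latter sum is at least the weighted sum of squared deviations from the mean, whose expectation is $\Psi/A(R)$. The exceptional event contributes negligibly to that expectation. So each iteration shrinks $\Psi$ by a factor $1-\Omega(1/\log m)$ in expectation.

Unless we restart, w.h.p. all the final $p_v$ are within an arbitrarily small inverse polynomial of one of them, which we call $\nu$. The distribution $p_v$ is reached from $v$ by following the $\rho$ matchings lazily, in reverse order. Each such move preserves $A$, so it adds at most the load of one family of walks. The tiny difference $p_v-\nu$ can be routed along a spanning forest of $H[C]$; the distributions overlap, so they lie in one component. This is a cheap routing of $A|_R$.

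*Extending the core.* Apply Lemma 5.3 with $\sigma=A$ and $\tau=A|_R$. The cut has capacity at most $4\varepsilon|A|$, and $A(U)\ge|A|/64-4\varepsilon|A|\ge|A|/(2\rho)$. If $|U|\le|C|/2$, restart. Otherwise make $S$ one part and intersect the old parts with $U$. The new inner weighting is at most $A|_U+Y$, which has a cheap routing. ∎

*Proof of Lemma 5.1.* We split clusters recursively, starting from $V(H)$. Let $\partial_C(v)$ be the live capacity from $v\in C$ to the outside of $C$ when $C$ is created. Each cluster has a distribution $\nu_C$ and a routing of $\partial_C$ to $\nu_C$. At the root, $\partial_C=0$ and $\nu_C$ is arbitrary.

To split $C$, apply Lemma 5.4, obtaining a partition with inner weighting $A$ routed to $\nu$. Then apply Lemma 5.3 with $\sigma=\partial_C$ and $\tau=A$, obtaining $U,S,Y,\varphi$ and $\sigma'$.

The weighting $\sigma'\le2\partial_C$ is routed both to $\nu$ and to $\nu_C$. Subtracting these routings and dividing by $\varphi$ gives a unit flow from $\nu$ to $\nu_C$, which we call the *bridge*. Sending an amount $s\varphi$ over the bridge incurs at most $2s$ times the load of the routing of $\partial_C$, plus $s$ times a cheap load. If $\varphi=0$, nothing below uses the bridge.

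We create three kinds of nodes.

- The nonempty intersections of parts with $S$ become child clusters of $C$, with distribution $\nu_C$. Their boundaries total at most $(\partial_C+Y+A)|_S$. The first term is already routed. The other two have weight at most $6\varepsilon\varphi$; route them to $\nu$ and then over the bridge.
- If $U\neq\emptyset$, it becomes an auxiliary child of $C$, with distribution $\nu$. Its edge has capacity at most $\partial_C(U)+|Y|\le2\varphi$, and is realized by the bridge.
- The nonempty intersections of parts with $U$ become child clusters of $U$, with distribution $\nu$. Their boundaries have cheap routings to $\nu$.

Edges between nodes with the same distribution get the zero flow. A singleton cluster $\{v\}$ gets the leaf $v$ as its child, and this edge is realized by the routing of $\partial_{\{v\}}$. Finally we delete edges of capacity zero.

There are $O(\log m)$ levels, and the clusters on a level are disjoint. From one level to the next, the total load of the boundary routings is multiplied by at most $1+12\varepsilon$ and increased by $u\operatorname{polylog}m$. Their length increases by $D\operatorname{polylog}m$. This proves part 3, and part 2 holds by construction.

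Each edge takes part in $O(\rho^2\log^2m)$ uses of Lemma 5.2. Taking $D$ to be $2t$ times this bound proves part 1. All clusters on a level are processed in parallel, so the construction is a sweep. ∎

**Applying the flows.** We never list the $\phi_a$ explicitly. Each of the following is a linear map with an arithmetic circuit of size $m^{1+o(1)}$ and depth $m^{o(1)}$:

- following the walks of Lemma 5.2 from prescribed weights at either end, using its dynamic program;
- summing or distributing weight within clusters;
- routing along a spanning forest.

All boundary routings on one level form a single linear map. It is composed of polylogarithmically many of these operations and one application of the previous level's map. Hence $F\mapsto\sum_aF_a\phi_a$ is computed by a sweep. Reversing the circuit computes its transpose, which gives all the numbers $g\cdot\phi_a$.

The weights in Lemma 5.2 are dyadic with $m^{o(1)}$ bits, so its decisions are exact. We evaluate the linear maps with $m^{o(1)}$ bits, enough for additive error $2^{-\log^2m}$. Such errors are negligible for $\Psi$, $\Pi$ and $\Phi_\mu$. Errors in divergence are removed by the repair in Section 4.5.

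### 5.3 Combining the Scales

*Proof of Lemma 4.3.* Let $G_0=G$ and $h_j=t^{j+1}\min_e\ell_e$. We maintain that all lengths in $G_j$ are multiples of $h_j/t$. Apply Lemma 5.1 to $G_j$ in these units, with capacities scaled to integers, to obtain a forest $T_j$.

Give each $a\in T_j$ length $h_j$ and gradient $g\cdot\phi_a$. Let $G_{j+1}$ consist of $T_j$ and the dead edges of $G_j$. Dead edges keep their capacities and gradients, and their lengths are raised to at least $h_j$.

Each live edge of $G_j$ defines a test cycle: traverse the edge and return along $T_j$. The cycle has the edge's capacity and is assigned length $h_j$. Its gradient is the sum around the cycle.

We build $J=\Theta(\sqrt{\log m})$ stages. Then $t^J=m^{O(1)}$, while a polylogarithmic loss per stage accumulates to only $m^{o(1)}$. In particular, every $G_j$ has size $m^{1+o(1)}$. We build $O(\log m)$ independent chains in this way and take all their forests and test cycles.

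*Part 1.* The *image* of an edge $e\in G$ in $G_0$ is itself. To obtain its image in $G_{j+1}$, replace every live edge of its image in $G_j$ by the corresponding forest path. Images have $O(\log m)^J$ edges.

For a forest edge $a\in T_j$, let $\chi(a,e)$ be its multiplicity in the image of $e$ in $G_{j+1}$. For a test cycle at stage $j$, use the multiplicity of its defining edge in the image in $G_j$. The capacity identity follows by induction from Lemma 5.1(2). If $\ell_e>h_j$, then $e$ is dead at all stages up to $j$, so it contributes to no shortcut of stage $j$.

*Part 2.* Process the stages in decreasing order. At stage $j$, add the prescribed flows on its forest edges and test cycles, and then replace each $a\in T_j$ by $\phi_a$. The test cycles put congestion at most $\lambda$ on $T_j$, by the definition of its capacities, and each has $O(\log m)$ edges of length at most $h_j$.

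The replacement preserves gradient and divergence. It multiplies cost and congestion by at most $\alpha+1$. Over all stages the loss is $m^{o(1)}$.

*Part 3.* Fix one chain and put $P_0=P$. If $P_j$ has no dead edges, stop, and let $\hat P$ be the path in $T_j$ between its ends. Otherwise obtain $P_{j+1}$ by replacing each maximal run of live edges by the path in $T_j$ between the ends of that run.

Let $\mathcal T(P)$ contain the test cycles of the live edges of all the $P_j$, with multiplicity. As a flow, the forest path of a run is the sum of the forest paths of its edges. The gradient identity therefore telescopes. As a multiset, $P_j$ is contained in the images of the edges of $P$, and so is $\hat P$. This gives the bound on occurrences.

Let $X_j$ be the length of $P_j$ in $G_j$, or zero if we stopped earlier. An edge of length $\ell$ is dead with probability at most $\min(1,\ell/h_j)$. If $P_j$ has $d\ge1$ dead edges, it has at most $2d$ live runs, and each is replaced by a path of length $O(h_j\log m)$. Hence

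$$\mathbb E[X_{j+1}]\le O(\log m)\,\mathbb E[X_j],\qquad\text{so}\qquad\mathbb E[X_j]\le m^{o(1)}\ell(P)\quad\text{for all }j\le J.$$

If we have not stopped before stage $J$, then $X_J\ge h_{J-1}$. With a large enough constant in $J$, this has probability at most $1/4$.

The walk $P_j$ has at most $tX_j/h_j$ edges. The shortcuts in $\hat P\cup\mathcal T(P)$ therefore have total length $O(t\log m)\sum_jX_j$. By Markov's inequality this is $m^{o(1)}\ell(P)$ with probability at least $3/4$. Each chain thus succeeds with constant probability, and w.h.p. some chain does. ∎

This completes the proofs of Theorems 3.1 and 1.1.

## 6 More External-Memory Algorithms

**Corollary 6.1.** *With polynomially bounded integer data, maximum flow, minimum $s$–$t$ cut, maximum-weight bipartite matching and densest subgraph can be solved exactly, w.h.p., using $E^{1+o(1)}/\sqrt B$ I/Os.*

*Proof.* Maximum flow and weighted bipartite matching are minimum-cost circulation problems with $O(E)$ arcs.

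For a minimum cut we need the vertices reachable from $s$ in the residual graph of a maximum flow. Give every residual arc capacity $V$, and join each vertex to a new sink by a unit arc. A maximum flow from $s$ saturates exactly the new arcs at reachable vertices.

Goldberg [15] reduces densest subgraph to $O(\log V)$ minimum cuts, each with $O(E)$ arcs and polynomially bounded capacities. ∎

**Extraction in the external semi-streaming model.** Suppose a sketch yields a graph with $V\operatorname{polylog}V$ edges. Each of these problems can then be solved on that graph in $V^{1+o(1)}/\sqrt B$ I/Os.

For example, the densest subgraph algorithm of [4] ends with a peeling procedure that costs $\widetilde O(V^2/B)$ I/Os for constant $\epsilon$ and loses a factor of 2. Replacing it by Corollary 6.1 lowers that cost to $V^{1+o(1)}/\sqrt B$ and improves the approximation from $2(1+\epsilon)$ to $1+\epsilon$. The sketch is unchanged. Extraction, however, uses $V^{1+o(1)}$ working disk space, slightly more than the model of [4] allows.

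## 7 Related Work

**External-memory graph algorithms.** Chiang et al. [10] introduced the PRAM simulation used here. Mehlhorn and Meyer [24] solve undirected breadth-first search in $O(\sqrt{VE/B}+\mathrm{sort}(E))$ expected I/Os. They too obtain $\sqrt B$ by balancing repeated scans against random fetches. Cao, Fineman, Russell and Yang [7] come within polylogarithmic factors of sorting for topological order and strong components.

**Interior point methods.** Descent by min-ratio cycles is due to Chen et al. [9], and the solver we invoke is from [8]. Gao, Liu and Peng [12] and Axiotis, Mądry and Vladu [3] exploit the fact that few coordinates change substantially along a short stretch of the central path. Our use of it is to make the number of *sequential* operations sublinear. The new ingredient for this is the rule for fetching arcs and its analysis in Lemma 4.5.

**Routing with lengths and capacities.** Section 5 adapts the cut-matching game of Khandekar, Rao and Vazirani [21] and the hierarchical decomposition of [26]. Controlling length and congestion together is the subject of hop-constrained oblivious routing [14], length-constrained expanders [20] and low-step flow emulators [16]. That line of work has given almost-optimal parallel algorithms for *approximate, undirected* minimum-cost flow [18]. Our passage through the scales follows the pattern of [2, 16]. Lemma 5.2 combines exponential edge lengths [13], simultaneous multiplicative growth [23] and path counting [11, 17].

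## 8 Conclusion

Exact flow and matching do not require one random access per edge. With $\sqrt B\,E^{o(1)}$ sweeps over the graph, only $E^{1+o(1)}/\sqrt B$ operations need to be performed one at a time.

Three questions remain open. The first is whether the bound can be lowered to $E^{1+o(1)}/B$, which in our approach would require fetching arcs in blocks. The second is whether $E^{o(1)}(\sqrt{VE/B}+E/B)$ is attainable on dense graphs. The third is whether the subpolynomial overhead can be made polylogarithmic.
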